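# Manin's conjecture and étale homological stability for rational curves on general Fano hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a general hypersurface of degree $d$ in $n\ge d+3$ variables, in characteristic zero or in large characteristic. We prove that the spaces of based rational curves on $X$ satisfy étale homological stability, with a linear stable range. When $X$ is defined over a large finite field $\mathbb F_q$, we prove Manin's conjecture for $X$ over $\mathbb F_q(t)$, with Peyre's constant and a power saving. For general forms of large degree, the best previous result required $n>2d(d-1)$. Our range passes the square-root barrier $n>2d$ of the circle method.

## 1. Introduction

Farb and Wolfson [FW] set up a dictionary in which stability of étale cohomology, as a Galois representation, corresponds to asymptotic point counts over finite fields. They realize it for configuration spaces as a "proof of concept". A principal target of this programme, proposed by Ellenberg and Venkatesh [EV], is Manin's conjecture over $\mathbb F_q(t)$. There the relevant spaces parametrize rational curves on a Fano variety. We establish both sides of the dictionary for general Fano hypersurfaces of index at least three.

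Fix $d\ge2$ and $n\ge d+3$, and put $r=n-d$. All constants depend only on $n$ and $d$. For a form $F$ of degree $d$ in $n$ variables, let $X\subset\mathbb P^{n-1}$ be its zero locus and $X^\times\subset\mathbb A^n\setminus0$ the punctured cone. For $x\in X^\times$, let $M_e(x)$ be the space of degree $e$ morphisms $\mathbb P^1\to X$ sending $\infty$ to $[x]$.

If $F$ is defined over $\mathbb F_q$ and $v$ is a closed point of $\mathbb P^1$ with residue field of size $q_v$, put
$$\sigma_v=\frac{\#X^\times(\mathbb F_{q_v})}{q_v^{\,n-1}}=\Big(1-\frac1{q_v}\Big)\frac{\#X(\mathbb F_{q_v})}{q_v^{\,n-2}}.$$

There are a nonzero polynomial $\Delta$ over $\mathbb Z$ in the coefficients of $F$, and constants $c_0,q_0,\delta>0$, for which the following two theorems hold.

**Theorem A (Manin's conjecture).** *Let $q\ge q_0$, and let $F$ be a form over $\mathbb F_q$ with $\Delta(F)\ne0$. For $e\ge c_0$,*
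$$\#\mathrm{Mor}_e(\mathbb P^1,X)(\mathbb F_q)=\frac{q^{re+n-1}}{q-1}\prod_v\sigma_v\cdot\big(1+O(q^{-\delta e})\big).$$

**Theorem B (étale homological stability).** *Let $k$ be any field and $\ell$ a prime invertible in $k$. Let $F$ be a form over $k$ with $\Delta(F)\neq0$, and let $x\in X^\times(k)$. The isomorphism class of the Galois representation $H^i(M_e(x)_{\bar k},\mathbb Q_\ell)$ is independent of $e$ for $e\ge c_0(i+1)$.*

The left side of Theorem A counts the points of $X(\mathbb F_q(t))$ of height $q^e$. The main term is the one predicted by Manin and Peyre [Pe]. The field may be fixed, and may be a prime field, while $e\to\infty$. In every sufficiently large characteristic, the theorem covers a proportion $1-O(1/q)$ of all forms.

### Previous results

The circle method gives an asymptotic formula in the following cases, under hypotheses on $q$ and on the characteristic.

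- For all smooth hypersurfaces with $n>(d-1)2^d$, by Lee's function field version [Le] of Birch's theorem [Bi].
- For smooth cubics with $n\ge8$, by Browning and Vishe [BV]. Glas and Hochfilzer [GH] treat diagonal cubics with $n=7$ and give an upper bound for $n=6$.
- For Fermat hypersurfaces with $n$ at least about $4d$, by Sawin [Sa]. Hase-Liu [HL2] reaches $n>2d$ in Waring's problem.
- For all smooth hypersurfaces with $n>2d(d-1)$, by Hase-Liu [HL1].

Even square-root cancellation in every minor arc sum gives only $n>2d$. To my knowledge, the asymptotic formula was not known for any smooth Fano hypersurface with $d\ge3$ and $n\le2d$. Theorem A includes, for example, general cubic forms in six variables and general quintic forms in eight.

Homological stability for spaces of rational curves goes back to Segal [Se] and Cohen–Jones–Segal [CJS]. Das, Lehmann, Tanimoto and Tosteson [DLTT] applied it to Manin's conjecture for quartic del Pezzo surfaces. For affine hypersurfaces with $n>2^d(d-1)$, Browning and Sawin [BS] constructed a spectral sequence for the cohomology. It gives stability if its differentials are independent of the degree.

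### Scope

When $n\le d+2$, multiple covers of lines form a family of at least the expected dimension, and Manin's conjecture requires removing them. So $n\ge d+3$ is the full range in which Theorem A is expected as stated.

Some generality hypothesis is also necessary. For even $n<2d$, a smooth $X$ can contain a linear space that carries more curves than the main term. Unlike [HL1], we treat only forms with constant coefficients, and we say nothing about those with $\Delta(F)=0$.

### Method

We use no exponential sums. We compare the equation $F(f)=0$, for $f\in k[t]^n$, with the congruences $F(f)\equiv0\pmod h$, where $h$ runs over monic polynomials of degree $K$. Solutions of the congruences are easy to count. A contracting $\mathbb G_m$-action concentrates their cohomology along the solutions of the equation.

We then compare the two problems locally, at every sufficiently free solution with at most $K$ base points. Artin's vanishing theorem bounds the contribution of the other solutions. The modulus $h$ costs $K$ cohomological degrees, while having more than $K$ base points is a condition of codimension $(r-1)(K+1)$. So there is a linear gain exactly when $r\ge3$.

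The use of a contractible space of auxiliary divisors is inspired by Gaitsgory–Lurie [GL]. Lemma 4.3 is a form of the implicit function theorem of Tougeron [To], in the spirit of Drinfeld [Dr]. Section 2 builds on the bend-and-break method of Harris–Roth–Starr [HRS].

## 2. Most rational curves are very free

Let $X$ be smooth, and put $E=\ker(\nabla F:\mathcal O_X(1)^n\to\mathcal O_X(d))$. For a map $g:\mathbb P^1\to X$, let $\mu(g)$ be the least degree of a line bundle summand of $g^*E$. The bundle $g^*E$ has rank $n-1$ and degree $r\deg g$, and each summand has degree at most $\deg g$. Hence $\mu(g)\ge-d\deg g$.

**Proposition 2.1.** *There are a nonzero integer polynomial $\Delta$ and a constant $c_1$ with the following property. If $\Delta(F)\neq0$ in an algebraically closed field, then $d$ is invertible, $X$ is smooth, and for all $x\in X^\times$ and $e\ge1$:*

1. *$\dim M_e(x)\le re$;*
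2. *if $W\subset M_e(x)$ is irreducible of dimension $re-\kappa$, then a general $g\in W$ satisfies $\mu(g)\ge e/c_1-c_1(\kappa+1)$.*

Bounds of this kind in characteristic zero are due to Lehmann–Riedl–Tanimoto [LRT]. We need them for all $e$ in a fixed positive characteristic, so we reduce to finitely many degrees.

*Proof.* **Step 1: bounded degrees.** Let $F$ be a general complex form with algebraically independent coefficients. For a subvariety $Y\subset X$ with resolution $\tilde Y$, let $a(Y)$ be the least $a$ for which $K_{\tilde Y}-aK_X|_{\tilde Y}$ is pseudo-effective. We use three known results.

- The fibres of the evaluation map $\overline{\mathcal M}_{0,1}(X,e)\to X$ have dimension $re-2$ (Riedl–Yang [RY]). Thus $\dim M_e(x)\le re$.
- Every subvariety $Y\subsetneq X$ has $a(Y)<1$ (Jovinelly–Lehmann–Riedl [JLR, Theorem 1.9]).
- For smooth projective varieties of bounded dimension with a big semiample Cartier divisor, only finitely many such thresholds exceed any given positive number (Di Cerbo [DC], Hacon–Jiang [HJ]).

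Hence there is $\epsilon>0$ with $a(Y)\le1-\epsilon$ for all $Y\subsetneq X$.

Suppose that $M_e(x)$ has a component of dimension $re$ on whose general member $g^*T_X$ is not ample. Its curves sweep out a proper subvariety $Y$. Otherwise, by generic smoothness, $g^*T_X(-1)$ would be generically globally generated. The curves lift to a dominant family on $\tilde Y$, whose general member is free. Therefore
$$re\le-\deg g^*K_{\tilde Y}+\dim Y\le(1-\epsilon)re+n.$$
This is impossible for $e\ge e_0$, for a suitable $e_0\ge1$.

If $g^*T_X$ is ample, then so is $g^*E$. Indeed, a quotient line bundle of $g^*E$ of degree $\le0$ would split the pullback of $0\to\mathcal O\to E\to T_X\to0$. But the class of that extension maps to $\pm e\ne0$ in $H^1(\mathbb P^1,\Omega^1)$.

Put $e_1=n+2e_0$. We have shown that, for all $x$:

- **(H1)** $\dim M_e(x)\le re$ for $e\le e_1$;
- **(H2)** $\dim\{g\in M_e(x):\mu(g)\le0\}<re$ for $e_0\le e\le e_1$.

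These conditions, together with smoothness of $X$ and invertibility of $d$, define a constructible subset of the space of forms over $\mathbb Z$. It contains the generic point, so it contains a nonempty open set $\{\Delta\neq0\}$. From now on $F$ lies in this set, and the characteristic is arbitrary.

**Step 2: maximal degeneration.** Let $N_e(y)$ be the fibre of $\overline{\mathcal M}_{0,1}(X,e)\to X$ over $y$. It is proper, with finite stabilizers [AO]. Its locus of maps with smooth domain is $M_e(x)/\mathrm{Aut}(\mathbb A^1)$, where $y=[x]$.

Root the dual tree of a stable map at the marked component. Let $e_v$ be the degree of a vertex $v$, and $s_v$ its number of children. If there are $\nu$ nodes, then
$$\sum_v(re_v-2+s_v)=re-2-\nu.\tag{2.1}$$
Define nonnegative integers
$$\gamma_v=\begin{cases}s_v-2&\text{if }e_v=0,\\ s_v+\max(0,\,re_v-2-n)&\text{if }e_v>0.\end{cases}$$

*Claim.* An irreducible closed $Z\subset N_e(y)$ of dimension $re-2-\kappa$ contains a stable map with $\sum_v\gamma_v\le\kappa$.

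Let $\nu$ be the largest number of nodes occurring in $Z$. Locally, the persistence of each node is one equation. So $Z$ contains a complete irreducible family $Z'$ of dimension at least $\dim Z-\nu$, with a constant dual tree having $\nu$ edges.

After a finite cover, label the components and fix them one at a time, starting from the root. Once the earlier components are fixed, the component $v$ moves in a complete family of pointed maps with smooth domain. The image $y_v$ of its root point is fixed. We show that this family has dimension at most $re_v-2+s_v-\gamma_v$.

If $e_v=0$, the family has dimension zero, because $\mathcal M_{0,s_v+1}$ is affine.

Suppose $e_v>0$. Forgetting the other $s_v$ points is quasi-finite on the family, because configuration spaces of $\mathbb A^1$ are affine. A complete family of such one-pointed maps has dimension at most $n$. Otherwise there would be a complete curve of two-pointed maps with smooth domain, sending the two points to $y_v$ and to some fixed $y'\ne y_v$. Such maps form a finite quotient of a quasi-affine variety, as one sees by normalizing their leading and constant coefficients. So no such curve exists. If $re_v-2<n$, then (H1) improves the bound $n$ to $re_v-2$. This is the required bound.

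Summing over $v$ and using (2.1) gives $\dim Z'\le re-2-\nu-\sum\gamma_v$, which proves the claim.

In particular $\kappa\ge0$. So $\dim N_e(y)\le re-2$ for all $e$, which is (1). It then follows from (2.1) that the maps with singular domain form a locus of dimension at most $re-3$.

**Step 3: cutting into pieces.** Let $Z\subset N_e([x])$ be the closure of the image of $W$. It has dimension at least $re-2-\kappa$. Take the stable map given by the claim.

Work from the leaves towards the root. Cut the edge from $v$ to its parent whenever the part still attached at and below $v$ has degree at least $e_0$. Say there are $m$ cuts. Every resulting piece, except possibly the root piece, has degree at least $e_0$.

We have $e_v\le n+\gamma_v$ and $s_v\le2+\gamma_v$. So a piece with top vertex $v$ has degree at most $e_v+s_ve_0\le e_1(1+\gamma_v)$. The pieces of degree greater than $e_1$ therefore have total degree at most $2e_1\kappa$.

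Now require only that the $m$ cut nodes persist. This gives an irreducible family in $Z$ of dimension at least $re-2-m-\kappa$. Its members are glued from $m+1$ stable maps, with the same degrees and in the same pattern as our pieces.

Given the earlier pieces, a piece of degree $e'$ with $s'$ children varies in a space of dimension at most $re'-2+s'$. By (2.1), these bounds sum to $re-2-m$. So in the generic member $\Gamma\to X$ of the family, all but at most $\kappa$ pieces are generic points of components attaining the bound.

Call such a piece *good* if its degree lies in $[e_0,e_1]$. By Step 2 and (H2), a good piece is irreducible and has $\mu\ge1$. The remaining pieces have total degree $D\le3e_1\kappa+e_0$, and there are at least $(e-D)/e_1$ good pieces.

Let $\mathcal L$ be a line bundle on $\Gamma$ of degree $-1$ on each good piece, and of degree $de_v$ on every other component $v$. Then $E|_\Gamma\otimes\mathcal L$ is globally generated on each component. Since $\Gamma$ is a tree, $H^1(\Gamma,E|_\Gamma\otimes\mathcal L(-\infty))=0$, where $\infty$ is the marked point.

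Extend $\mathcal L$ over a one-parameter deformation of $\Gamma$ to the generic point of $Z$. By semicontinuity, a general $g\in W$ has
$$\mu(g)\ge-\deg\mathcal L\ge(e-D)/e_1-dD.$$
This proves (2). ∎

## 3. Sheaf-theoretic tools

We use constructible $\mathbb Q_\ell$-complexes, and all functors are derived. Cohomology is taken over $\bar k$ and carries its Galois action. Write $\langle m\rangle=[2m](m)$. For a locally closed subset $Z$, write $\mathbf 1_Z$ for the constant sheaf on $Z$ extended by zero. We use four standard facts.

**(S1) Contraction** [Br]. Let $\mathbb G_m$ act linearly with positive weights on an affine space $V$, and let $\mathcal G$ be an equivariant complex. Then $R\Gamma_c(V,\mathcal G)$ is the costalk of $\mathcal G$ at the origin. Consequently $R\Gamma_c(Q,i^!\mathcal G)\cong R\Gamma_c(V,\mathcal G)$ for every nonempty closed invariant subset $i:Q\hookrightarrow V$.

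**(S2) Hyperbolic localization** [Br, Theorem 1]. Let $\mathbb G_m$ act on $Z\times A^+\times A^-$, trivially on the smooth variety $Z$, and linearly with positive and negative weights on $A^+$ and $A^-$ respectively. Let $i_\pm$ be the inclusions of $Z\times A^\pm$, and $\pi_\pm$ their projections to $Z$. Then $\pi_{+*}i_+^!\mathcal G\cong\pi_{-!}i_-^*\mathcal G$ for equivariant $\mathcal G$.

**(S3) Perverse amplitude** [BBD, §§4.1–4.2]. A sheaf with support of dimension at most $a$ lies in ${}^pD^{\le a}$. Direct image $p_*$ along an affine morphism preserves ${}^pD^{\le a}$. If $i$ is a closed immersion defined by $m$ equations, then $i^!$ sends ${}^pD^{\le a}$ into ${}^pD^{\le a+m}$. If $\mathcal G\in{}^pD^{\le a}$ and $B$ is closed, then $H^s_c(B,\mathcal G)=0$ for $s>a+\dim B$.

**(S4) Gysin maps.** For a coordinate subspace $\iota:T\times\mathbb A^{m'}\hookrightarrow T\times\mathbb A^m$, its fundamental class gives a natural map $\iota^*\mathcal G\to\iota^!\mathcal G\langle m-m'\rangle$. These maps are transitive. They are compatible with étale pullback and with closed immersions in $T$. By relative purity, the map is an isomorphism if, near the subspace, $\mathcal G$ is pulled back along a smooth retraction onto the subspace.

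**Perturbing an equation.** Let $T$ be a smooth variety, $\Omega\subset T$ an open subset, $P$ a vector space, and $\phi:T\to P$ a morphism. For a finite list $\mathbf g=(g_1,\dots,g_m)$ of morphisms $T\to P$, let $\mathcal G(\mathbf g)$ be the constant sheaf on
$$\Big\{(\tau,w)\in\Omega\times\mathbb A^m:\ \phi(\tau)=\sum_i w_ig_i(\tau)\Big\},$$
extended by zero to $T\times\mathbb A^m$. With $0:T\to T\times\mathbb A^m$ the zero section, put
$$\Lambda(\mathbf g)=0^!\,\mathcal G(\mathbf g)\langle m\rangle.$$
This complex is supported on $\phi^{-1}(0)$, and $\Lambda(\emptyset)=\mathbf 1_{\Omega\cap\phi^{-1}(0)}$. For a sublist $\mathbf g'\subset\mathbf g$, (S4) gives a map $\Lambda(\mathbf g')\to\Lambda(\mathbf g)$. These maps are transitive.

**Lemma 3.1.** *If $\mathbf g'\subset\mathbf g$ span the same submodule of $P\otimes\mathcal O_T$, then $\Lambda(\mathbf g')\to\Lambda(\mathbf g)$ is an isomorphism.*

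*Proof.* Locally on $T$, express the extra members of $\mathbf g$ in terms of $\mathbf g'$. This exhibits $\mathcal G(\mathbf g)$ as the pullback of $\mathcal G(\mathbf g')$ along a linear retraction. Apply (S4). ∎

## 4. The comparison theorem

In §§4.1–4.4, $X$ is any smooth hypersurface over a field $k$ in which $d$ is invertible, and $x\in X^\times(k)$.

### 4.1 Statement

Let $P_m$ be the space of polynomials in $t$ of degree less than $m$. Put
$$V=xt^e+P_e^n,\qquad Q=\{f\in V:F(f)=0\}.$$
For $f\in V$ we have $F(f)\in P_{de}$. The space $M=M_e(x)$ is the open subset of $Q$ where the coordinates of $f$ have no common factor. Every $f\in Q(\bar k)$ is uniquely a product $ug$, with $u$ monic and $g\in M_{e-\deg u}(x)$.

Put $b=2nd$. The partial derivatives of $F$ form a regular sequence, so the ideal they generate contains all forms of degree greater than $n(d-2)$. Hence
$$(x_1,\dots,x_n)^b\subset(\partial_1F,\dots,\partial_nF)^2.\tag{4.1}$$

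Fix $K\ge1$ with $(b+1)K\le e$. Let $B\subset Q$ be the closure of the set of $f=ug$ with $\deg u>K$ or $\mu(g)<dK$.

Let $S\cong\mathbb A^K$ be the space of monic polynomials of degree $K$. Let $j:S\hookrightarrow\bar S\cong\mathbb P^K$ be its inclusion in the space of effective divisors of degree $K$ on $\mathbb P^1$.

For a smooth quasi-projective $\mathbb P^1$-scheme $\mathcal X$, let $\rho:R(\mathcal X)\to\bar S$ be the Weil restriction. It parametrizes a divisor $D$ together with a section of $\mathcal X$ over $D$, and it is smooth over $\bar S$. Put
$$\mathcal H(\mathcal X)=\rho_!\rho^!\mathbb Q_\ell,\qquad A_K(\mathcal X)=R\Gamma\big(\bar S,\ \mathcal H(\mathcal X)\otimes j_*\mathbb Q_\ell\big).$$

We apply this to the following smooth $\mathbb P^1$-scheme $\mathcal X_e$. Over $\mathbb A^1$ it is $X^\times\times\mathbb A^1$. Over the chart $z=1/t$ it is
$$\{(z,y)\in\mathbb A^1\times\mathbb A^n:\ z^{-1}F(x+zy)=0,\ x+zy\ne0\}.$$
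The two charts are glued by $f=t^e(x+zy)$. The fibre at $\infty$ is the affine space $\nabla F(x)\cdot y=0$. The sections of $\mathcal X_e$ are exactly the points of $M$.

**Theorem 4.1.** *Suppose $\dim B\le re-2K-2$. Then for every integer $i\le K$ there is a Galois-equivariant isomorphism*
$$H_c^{2re-i}(M,\mathbb Q_\ell)(re)\cong H^{-i}\big(A_K(\mathcal X_e)\big).$$

The maps giving this isomorphism will be defined over $k$. So we may check that they are isomorphisms over $\bar k$.

We apply §3 with
$$T=S\times V,\qquad\Omega=\{(h,f):\gcd(h,f_1,\dots,f_n)=1\},\qquad P=P_{de},\qquad\phi(h,f)=F(f).$$
Let $p:T\to V$ be the projection, and put $L(\mathbf g)=p_*\Lambda(\mathbf g)$. This complex is supported on $Q$. The open inclusion $S\times M\subset\Omega\cap(S\times Q)$ gives maps
$$\mathbf 1_M\to L(\emptyset)\to L(\mathbf g).$$

We use three lists.

- $\mathbf g_b$ consists of the $h^bt^i$ with $0\le i<de-bK$.
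- $\mathbf g_1$ consists of $\mathbf g_b$ and the $ht^i$ with $0\le i<(b-1)K$.
- $\mathbf i\supset\mathbf g_b$ is a finite list generating the $\mathcal O(T)$-module of elements of degree less than $de$ in the ideal
$$I=(h,f_1,\dots,f_n)^b+J^2\subset\mathcal O(T)[t],\qquad J=(\partial_1F(f),\dots,\partial_nF(f)).$$

For $a\in\{1,b\}$, the list $\mathbf g_a$ is a basis of the multiples of $h^a$ in $P_{de}$. We will compute $L(\mathbf g_1)$ and $L(\mathbf g_b)$ globally. The complex $L(\mathbf i)$ lies between them, and we will compute it locally.

### 4.2 Local analysis

Fix a closed point $f^0=ug$ of $Q\setminus B$. Let $\operatorname{Spec}A\subset V$ be an affine neighbourhood of $f^0$, which we shrink as needed. Write $(f)$ and $J$ for the ideals of $A[t]$ generated by the $f_i$ and by the $\partial_iF(f)$. By (4.1),
$$(f)^b\subset J^2\subset J\subset(f).$$
Put $N=J^2\cap P_{de}(A)$.

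**Lemma 4.2.** *After shrinking, $(f)$ contains a monic polynomial $h_0$ of degree $K$.*

*Proof.* Some $f_i$ has unit leading coefficient, so $A[t]/(f)$ is a finite $A$-module. Its fibre at $f^0$ is $\bar k[t]/(u)$, which is spanned by $1,\dots,t^{K-1}$. By Nakayama's lemma, these elements span the module near $f^0$. Express $t^K$ in terms of them. ∎

**Lemma 4.3.** *After shrinking, $N$ has a finite generating list $\mathbf n$ with the following property. If $\mathbf g$ depends only on $h$, then $\Lambda(\mathbf g)\to\Lambda(\mathbf g\cup\mathbf n)$ is an isomorphism over $S\times\operatorname{Spec}A$. The same holds with $S$ replaced by the single point $h=0$.*

*Proof.* We first show that, after shrinking, the map
$$\nabla F(f):\big(J\cap P_e(A)\big)^n\longrightarrow N\tag{4.2}$$
is surjective. Let $\mathcal J$ be the ideal sheaf on $\mathbb P^1_A$ that extends $J$ and is trivial along $\infty$. Then (4.2) is the map on global sections induced by the surjection $\mathcal J(e-1)^n\to\mathcal J^2(de-1)$. It suffices to show that the kernel $\mathcal K$ of this surjection has $H^1(\mathcal K)=0$.

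Let $\mathcal K'\subset\mathcal K$ be the image of the Koszul map
$$\mathcal O\big(e-1-(d-1)e\big)^{\binom n2}\to\mathcal O(e-1)^n$$
of $\nabla F(f)$. Away from the zero locus of $\mathcal J$, which is finite over $A$, the sheaf $\mathcal K'$ equals $\mathcal K$ and is a subbundle. So $H^1(\mathcal K')$ surjects onto $H^1(\mathcal K)$.

By right exactness of $H^1$, the fibre of $H^1(\mathcal K')$ at $f^0$ is $H^1(\mathbb P^1,\mathcal K'|_{f^0})$. We have $\nabla F(f^0)=u^{d-1}\nabla F(g)$. So, modulo torsion, $\mathcal K'|_{f^0}$ is
$$u^{d-1}\cdot\ker\big(\nabla F(g)\text{ on }\mathcal O(e-1)^n\big)\cong g^*E\big(-(d-2)\deg u-1\big).$$
This bundle has no $H^1$, because $\mu(g)\ge dK$ and $\deg u\le K$. Nakayama's lemma now shows that (4.2) is surjective near $f^0$.

Choose $y_1,\dots,y_m\in(J\cap P_e(A))^n$ so that the elements $n_i=\nabla F(f)\cdot y_i$ generate $N$. Let $\mathbf n=(n_1,\dots,n_m)$, and define
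$$\theta:\operatorname{Spec}A\times\mathbb A^m\to V,\qquad\theta(f,\zeta)=f-\sum_i\zeta_iy_i.$$
In the expansion of $F(\theta)$ in $\zeta$, every coefficient of order at least two lies in $N$. Therefore
$$F(\theta(f,\zeta))=F(f)-\sum_i\varepsilon_i(f,\zeta)\,n_i,\qquad\varepsilon_i\equiv\zeta_i\pmod{(\zeta)^2},$$
for some $\varepsilon_i\in A[\zeta]$. Near $\zeta=0$, the map $(f,\zeta)\mapsto(f,\varepsilon)$ is étale and $\theta$ is a smooth retraction.

The coordinates of $\theta$ and of $f$ also generate the same ideal near $\zeta=0$. Indeed, $(\theta)\subset(f)$ because $J\subset(f)$. The quotient $(f)/(\theta)$ is a finite $A[\zeta]$-module, and it equals its product with the ideal $(\zeta)$. By Nakayama's lemma it vanishes near $\zeta=0$.

So the pullback of $\mathcal G(\mathbf g\cup\mathbf n)$ along $\varepsilon$ agrees, near $\zeta=0$, with the pullback of $\mathcal G(\mathbf g)$ along $\theta$. Apply (S4). The argument is the same when $h=0$. ∎

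**Lemma 4.4.** *The map $L(\mathbf g_1)\to L(\mathbf g_1\cup\mathbf i)$ is an isomorphism on $V\setminus B$.*

*Proof.* Both complexes vanish off $Q$, so we work near $f^0$. We have $I\subset(h)+J^2$.

Take an element $h\alpha+\beta$ of degree less than $de$, with $\beta\in J^2$. The monic polynomial $h_0^b$ lies in $J^2$. Reducing $\alpha$ modulo it, we may assume $\deg(h\alpha)<(b+1)K\le de$. Then $\deg\beta<de$ as well. So $\mathbf i$ lies in the span of $\mathbf g_1\cup\mathbf n$. Conversely, $\mathbf n$ lies in the span of $\mathbf i$.

By Lemmas 4.3 and 3.1, all the maps
$$\Lambda(\mathbf g_1)\to\Lambda(\mathbf g_1\cup\mathbf n)\to\Lambda(\mathbf g_1\cup\mathbf n\cup\mathbf i)\leftarrow\Lambda(\mathbf g_1\cup\mathbf i)$$
are isomorphisms over $S\times\operatorname{Spec}A$. ∎

**Lemma 4.5.** *The map $\mathbf 1_M\to L(\mathbf i)$ is an isomorphism on $V\setminus B$.*

*Proof.* Again we work near $f^0$. Write $h=h_0+\xi$ with $\xi\in P_K$, and use $\xi$ as the coordinate on the fibres of $p$. Since $h_0\in(f)$,
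$$I=(\xi,f_1,\dots,f_n)^b+J^2,\qquad\Omega=\{\gcd(\xi,f_1,\dots,f_n)=1\}.$$
Both are invariant under scaling $\xi$. So the module spanned by $\mathbf i$ is graded by degree in $\xi$, and its degree zero part is $N$.

By Lemma 3.1, we may replace $\mathbf i$ by a list of homogeneous generators $g_1,\dots,g_m$, of degrees $\nu_i\ge0$. Let $\mathbb G_m$ act trivially on $f$, with weight $1$ on $\xi$, and with weight $-\nu_i$ on $w_i$. Then $\mathcal G=\mathcal G(\mathbf i)$ is equivariant. Consider the sequence
$$0\to\mathcal G'\to\mathcal G\to\mathcal G_0\to0,$$
where $\mathcal G_0$ is the restriction of $\mathcal G$ to $\{\xi=0\}$, extended by zero.

Apply (S2) to $\mathcal G'$. Here $A^+$ has coordinate $\xi$, the space $A^-$ has as coordinates the $w_i$ with $\nu_i>0$, and $Z$ has the remaining coordinates. We have $i_-^*\mathcal G'=0$, and so $\pi_{+*}i_+^!\mathcal G'=0$.

Now take the $!$-restriction to the locus where the remaining $w_i$ vanish. This commutes with $\pi_{+*}$, so $p_*0^!\mathcal G'=0$. Thus
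$$L(\mathbf i)\xrightarrow{\ \sim\ }p_*0^!\mathcal G_0\langle m\rangle.$$

The right side is the complex $\Lambda(\mathbf i|_{\xi=0})$ on $\operatorname{Spec}A$, formed with the open set $\{\gcd(f_1,\dots,f_n)=1\}$. By naturality of Gysin maps, the composite map from $\mathbf 1_M$ is the map $\Lambda(\emptyset)\to\Lambda(\mathbf i|_{\xi=0})$.

The list $\mathbf i|_{\xi=0}$ spans $N$. So this map is an isomorphism, by Lemma 3.1 and the case $h=0$ of Lemma 4.3. ∎

### 4.3 Global analysis

**Lemma 4.6.** *Let $a\in\{1,b\}$.*

1. *$L(\mathbf g_a)\in{}^pD^{\le re+K}$.*
2. *$R\Gamma_c(V,L(\mathbf g_a))\langle re\rangle\cong A_K(\mathcal X_e)$.*
3. *The map $L(\mathbf g_b)\to L(\mathbf g_1)$ induces an isomorphism on $R\Gamma_c(V,-)$.*

*Proof.* Let $\bar Y_a\subset\bar S\times V$ be the scheme of pairs $(D,f)$ such that $f$ restricts to a section of $\mathcal X_e$ over $aD$. Its part over $S$ is
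$$Y_a=\{(h,f)\in\Omega:\ h^a\mid F(f)\}.$$

The restriction map $\bar Y_a\to R(\mathcal X_e)$ is a composite of torsors under vector bundles. One first lifts a section from $D$ to $aD$, using smoothness of $\mathcal X_e$. One then interpolates by an element of $V$, using $aK\le e$. Hence $\bar Y_a$ is smooth over $\bar S$, of relative dimension $ne-aK$.

If $\varpi:\bar S\times V\to\bar S$ is the projection, the trace maps give
$$\varpi_!\mathbf 1_{\bar Y_a}\langle ne-aK\rangle\cong\mathcal H(\mathcal X_e).\tag{4.3}$$
They are compatible with the Gysin map of the smooth pair $\bar Y_b\subset\bar Y_1$.

The list $\mathbf g_a$ has length $m=de-aK$. The sheaf $\mathcal G(\mathbf g_a)$ is the constant sheaf on the graph of $F(f)/h^a$ over $Y_a$. By (S3), $\Lambda(\mathbf g_a)$ lies in perverse degrees at most
$$(K+ne-aK)+m-2m=re+K.$$
Since $p$ is affine, (1) follows.

Let $i:S\times Q\hookrightarrow T$ be the inclusion. Projecting the graph to $T$ identifies $\Lambda(\mathbf g_a)$ with $i_*i^!\mathbf 1_{Y_a}\langle m\rangle$.

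Let $\mathbb G_m$ act by $f(t)\mapsto\lambda^ef(t/\lambda)$ and $h(t)\mapsto\lambda^Kh(t/\lambda)$. This action preserves $Q$ and $Y_a$, and it contracts $V$ to the point $xt^e\in Q$. Since $i^!$ commutes with $p_*$, (S1) gives
$$R\Gamma_c(V,L(\mathbf g_a))\cong R\Gamma_c(V,p_*\mathbf 1_{Y_a})\langle de-aK\rangle.\tag{4.4}$$
The extra coordinates $w_i$ of $\mathbf g_1$ cut out $Y_b$ transversally in $Y_1$. So, under (4.4), the map in (3) is induced by the Gysin map of $Y_b\subset Y_1$.

Write $j$ also for $S\times V\hookrightarrow\bar S\times V$. We claim that the natural map
$$\mathbf 1_{\bar Y_a}\otimes j_*\mathbb Q_\ell\to j_*\mathbf 1_{Y_a}\tag{4.5}$$
is an isomorphism.

Consider a point $(D'+s\infty,f)$ with $s\ge1$ and $D'\subset\mathbb A^1$. Étale locally, $\bar S=S'\times S''$, where $S'$ parametrizes divisors near $D'$ and $S''$ parametrizes divisors near $s\infty$. Recording the restrictions of $f$ to $a$ times each of these two divisors is a smooth map, since $aK\le e$.

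Along this map, $\mathbf 1_{\bar Y_a}$ is pulled back from an external tensor product. Near our point, the second factor is the constant sheaf on a closed subscheme smooth over $S''$, because $x+zy\neq0$ holds automatically near $z=0$. The boundary $\bar S\setminus S$ is pulled back from a smooth divisor in $S''$. So (4.5) is an isomorphism by smooth base change, the Künneth formula and purity.

The projection $\bar S\times V\to V$ is proper. By (4.5) and the projection formula,
$$R\Gamma_c(V,p_*\mathbf 1_{Y_a})\cong R\Gamma\big(\bar S,\ \varpi_!\mathbf 1_{\bar Y_a}\otimes j_*\mathbb Q_\ell\big),$$
compatibly with the Gysin map. Together with (4.3) and (4.4), this proves (2) and (3). ∎

### 4.4 Proof of Theorem 4.1

Let $s\ge2re-K$ and $U=V\setminus B$. The hypothesis on $B$ gives
$$s-1>re+K+\dim B\qquad\text{and}\qquad s-1>2\dim B.$$
By (S3) and Lemma 4.6(1), the map $H^s_c(U,-)\to H^s_c(V,-)$ is an isomorphism for each of $\mathbf 1_M$, $L(\mathbf g_b)$ and $L(\mathbf g_1)$. Consider
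$$H_c^s(U,\mathbf 1_M)\xrightarrow{\ \alpha\ }H_c^s(U,L(\mathbf g_b))\xrightarrow{\ \beta\ }H_c^s(U,L(\mathbf i))\xrightarrow{\ \gamma\ }H_c^s(U,L(\mathbf g_1\cup\mathbf i)).$$

By Lemma 4.5, $\beta\alpha$ is an isomorphism, so $\beta$ is surjective. By Lemmas 4.4 and 4.6(3), $\gamma\beta$ is an isomorphism, so $\beta$ is injective. Hence $\alpha$ is an isomorphism. Lemma 4.6(2) identifies its target. ∎

### 4.5 General hypersurfaces

**Corollary 4.7.** *There is a constant $c_0$ such that, if $\Delta(F)\ne0$, $K\ge1$ and $e\ge c_0K$, then $\dim B\le re-2K-2$. In particular, Theorem 4.1 applies.*

*Proof.* By Proposition 2.1(1), the $f=ug$ with $\deg u=m$ form a set of dimension at most $m+r(e-m)$. For $m>K$ this is at most $re-2(K+1)$, because $r\ge3$.

For $m\le K$, consider a component of $\{g\in M_{e-m}(x):\mu(g)<dK\}$, of dimension $r(e-m)-\kappa$. Proposition 2.1(2) gives
$$(e-K)/c_1-c_1(\kappa+1)<dK.$$
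This forces $\kappa\ge2K+2$ once $c_0$ is large. We also take $c_0\ge b+1$. ∎

## 5. Proof of Theorem A

Let $x\in X^\times(\mathbb F_q)$ and $e\ge c_0$. Put $K=\lfloor e/c_0\rfloor$, so that $K\ge e/(2c_0)$. Write $A_K=A_K(\mathcal X_e)$. The letter $C$ denotes constants depending only on $n$ and $d$.

**The trace on $A_K$.** Let $H=\bar S\setminus S$. The triangle $\mathbb Q_\ell\to j_*\mathbb Q_\ell\to\mathbf 1_H(-1)[-1]$ gives a triangle
$$R\Gamma(\bar S,\mathcal H(\mathcal X_e))\to A_K\to R\Gamma(H,\mathcal H(\mathcal X_e))(-1)[-1].\tag{5.1}$$

At a divisor $D$ defined over $\mathbb F_q$, the trace of Frobenius on $\mathcal H(\mathcal X_e)$ is $q^{-(n-1)K}$ times the number of sections of $\mathcal X_e$ over $D$. By smoothness, this equals
$$\sigma(D)=\prod_{v\in\operatorname{supp}D,\ v\ne\infty}\sigma_v.$$
Define numbers $a_m$ by
$$\sum_{m\ge0}a_m\tau^m=\prod_{v\ne\infty}\big(1+(\sigma_v-1)\tau^{\deg v}\big).$$
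Comparing Euler products gives
$$\sum_D\sigma(D)\tau^{\deg D}=\frac{1}{(1-\tau)(1-q\tau)}\sum_{m\ge0}a_m\tau^m.$$

The points of $H$ are the divisors $D+\infty$ with $\deg D=K-1$, and $\sigma(D+\infty)=\sigma(D)$. So (5.1) gives
$$\operatorname{Tr}(\mathrm{Frob}\mid A_K)=\sum_{\deg D=K}\sigma(D)-q\sum_{\deg D=K-1}\sigma(D)=\sum_{m\le K}a_m.\tag{5.2}$$

By Deligne's theorem [De], $|\sigma_v-1|\le Cq_v^{-(n-2)/2}\le Cq_v^{-3/2}$. Hence
$$|a_m|\le(Cq^{-1/2})^m.\tag{5.3}$$

**Betti numbers.** By Katz [Ka, Theorem 12], a subscheme of $\mathbb A^N$ defined by $N'$ equations of degree at most $d$ has total compactly supported Betti number at most $3(d+2)^{N+N'}$.

The scheme
$$\{(f,l)\in V\times P_e^n:\ F(f)=0,\ l\cdot f=1\}$$
is an affine bundle over $M$. Indeed, $l\mapsto l\cdot f$ maps $P_e^n$ onto $P_{2e}$ when $f$ has no common factor. So $\dim H_c^*(M)\le C^e$.

Next, stratify $R(\mathcal X_e)$ by the degree $m$ of the finite part of $D$. Its part over $H$ is a union of strata. Since the fibre of $\mathcal X_e$ at $\infty$ is an affine space, the $m$-th stratum has the same compactly supported cohomology, up to shift and twist, as
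$$\{(h,f):\ h\text{ monic of degree }m,\ f\in P_m^n,\ h\mid F(f),\ \gcd(h,f_1,\dots,f_n)=1\}.$$
For $m\ge1$, the equations $F(f)=hw$ and $l\cdot f=1+hw'$, with $l\in P_m^n$, define an affine bundle over this space. They amount to $O(m)$ equations of degree at most $d$ in $O(m)$ variables. By (5.1), $\dim H^*(A_K)\le C^K$.

**Conclusion.** For $i\le K$, Corollary 4.7 identifies $H_c^{2re-i}(M)(re)$ with $H^{-i}(A_K)$. For $i>K$, both groups have weights at most $-K$, by [De] and (5.1). The trace formula and (5.2) give
$$\Big|q^{-re}\#M(\mathbb F_q)-\sum_{m\le K}a_m\Big|\le C^eq^{-K/2}.$$

By (5.3), for large $q$ the product $\prod_{v\ne\infty}\sigma_v$ equals $1+O(q^{-1/2})$. It differs from $\sum_{m\le K}a_m$ by at most $C^Kq^{-K/2}$.

Take $\delta=1/(8c_0)$ and $q_0$ large, so that $C^eq^{-K/2}\le q^{-\delta e}$. Then
$$\#M_e(x)(\mathbb F_q)=q^{re}\prod_{v\ne\infty}\sigma_v\cdot\big(1+O(q^{-\delta e})\big).$$
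Finally, sum over the $\#X(\mathbb F_q)=\sigma_\infty q^{n-1}/(q-1)$ possible images of $\infty$. ∎

## 6. Proof of Theorem B

**Lemma 6.1.** *The Galois representations $H^*(A_K(\mathcal X_e))$ and $H^*(A_K(\mathcal X_{e+1}))$ are isomorphic in each degree.*

*Proof.* The construction $\mathcal H$ is covariantly functorial. It also makes sense for smooth schemes over $\mathbb P^1\times\Pi$, where $\Pi$ is a parameter scheme, and it commutes with base change.

Call a morphism of such schemes an *equivalence* if it induces an isomorphism on the cohomology of every geometric fibre. The fibre of $R(\mathcal X)$ over a geometric divisor $D$ is an iterated affine bundle over $\prod_{v\in\operatorname{supp}D}\mathcal X_v$. The stalk of $\mathcal H(\mathcal X)$ at $D$ is dual to the cohomology of this fibre. So an equivalence induces an isomorphism on $\mathcal H$. We will connect $\mathcal X_e$ and $\mathcal X_{e+1}$ by equivalences.

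Let $\Pi$ be the affine $k$-scheme of pairs $(x',l)$ such that $F$ vanishes on the span of $x$ and $x'$, and $l$ is a linear form with $l(x)=0$ and $l(x')=1$. The lines on $X$ through $[x]$ are cut out in $\mathbb P^{n-2}$ by $d\le n-3$ equations. So they form a nonempty, geometrically connected scheme. The scheme $\Pi$ maps smoothly onto it with geometrically connected fibres. Hence $\Pi$ is nonempty and geometrically connected.

Over the ring $\mathcal O(\Pi)[\lambda,t^{\pm1}]$, put
$$s=\big((1-\lambda)t^e+\lambda t^{e+1}\big)x+\lambda(1-\lambda)x'.$$
This vector is nowhere zero and satisfies $F(s)=0$. So $\nabla F(s)$ is nowhere zero, and there is a vector $\eta$ over the same ring with $\nabla F(s)\cdot\eta=1$.

Let $z=1/t$ and let $m$ be large. For new variables $(u,w)\in\mathbb A^n\times\mathbb A^1$, put
$$\nu=\nabla F(s)\cdot u,\qquad f=s+z^m\big(u+(w-\nu)\eta\big).$$
Then $\nabla F(s)\cdot(f-s)=z^mw$. It follows that $(u,w)\mapsto(f,\nu)$ is an isomorphism where $z\ne0$.

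For large $m$, Taylor expansion shows that $z^{-m}F(f)$ is a polynomial in $z$ congruent to $w$ modulo $z$. Also, some linear form over our ring takes the value $1$ on $s$. For large $m$, its value on $f$ is congruent to $1$ modulo $z$. So the closure of the set $\{z\ne0,\ f=0\}$ does not meet $z=0$.

Define $\mathcal Y$ over the $z$-chart as the hypersurface $z^{-m}F(f)=0$ with that set removed. Over the $t$-chart, define it to have constant fibre $X^\times\times\mathbb A^1_\nu\times\mathbb A^1_\lambda$. Glue the two charts by $(f,\nu)$.

Then $\mathcal Y$ is smooth over $\mathbb P^1\times\Pi\times\mathbb A^1_\lambda$, and its fibres over $t=\infty$ are affine spaces. Let $\mathcal Y_0$ and $\mathcal Y_1$ be the loci $\lambda=0$ and $\lambda=1$. On them $s$ equals $xt^e$ and $xt^{e+1}$ respectively. For large $m$, the vector $f$ therefore defines the outer maps in
$$\mathcal X_e\times\Pi\leftarrow\mathcal Y_0\to\mathcal Y\leftarrow\mathcal Y_1\to\mathcal X_{e+1}\times\Pi.$$

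All four maps are equivalences over $\mathbb P^1\times\Pi$. Over finite $t$, they add or remove a factor $\mathbb A^1$. Over $\infty$, they are maps between affine spaces.

So the pullbacks of $\mathcal H(\mathcal X_e)$ and $\mathcal H(\mathcal X_{e+1})$ to $\bar S\times\Pi$ are isomorphic over $k$. Tensor with $j_*\mathbb Q_\ell$ and push forward to $\Pi$. In each degree we obtain an isomorphism, defined over $k$, between the geometrically constant sheaves with fibres $H^*(A_K(\mathcal X_e))$ and $H^*(A_K(\mathcal X_{e+1}))$. Taking sections over the connected scheme $\Pi_{\bar k}$ proves the lemma. ∎

*Proof of Theorem B.* Take $K=i+1$ and $e\ge c_0K$. The scheme $M=M_e(x)$ has dimension at most $re$. It is cut out by $de$ equations in an open subset of $\mathbb A^{ne}$. So it is a local complete intersection of pure dimension $re$, and $\mathbb Q_\ell[re]$ is perverse on it.

By Corollary 4.7, $B\cap M$ has codimension at least $2K+2$ in $M$. By perversity, cohomology with supports in $B\cap M$ vanishes in degrees below $2K+2$.

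The complement $M\setminus B$ is smooth, because $H^1(g^*E(-1))=0$ there. Poincaré duality on $M\setminus B$ and Theorem 4.1 give Galois-equivariant isomorphisms
$$H^i(M)\cong H^i(M\setminus B)\cong\big(H_c^{2re-i}(M\setminus B)(re)\big)^\vee\cong\big(H_c^{2re-i}(M)(re)\big)^\vee\cong H^{-i}\big(A_K(\mathcal X_e)\big)^\vee.$$
By Lemma 6.1, the last group is independent of $e$. ∎
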